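\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{parg}[thm]{}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\alph{equation}}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\NN}{\mathcal{N}^1}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
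\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Span}{\operatorname{span}}

\title{The Picard number of divisors in Fano manifolds\\ of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $X$ be a Fano manifold of any dimension over an algebraically closed field of characteristic $p>0$. We prove that the curves lying in a prime divisor $D\subset X$ span a subspace of codimension at most $8$ in $\N(X)$; in particular $\rho_X-\rho_D\leq 8$. If this codimension is at least $3$ for some $D$, then $X$ has an equidimensional fibration in del Pezzo surfaces, whose base is a Fano manifold when $p\geq 3$. If it is at least $4$ and $p\geq 5$, then a finite \'etale cover of $X$ is a product. The proof uses neither the minimal model program nor Kodaira vanishing.
\end{abstract}

{\footnotesize\tableofcontents}

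\section{Introduction}
Let $X$ be a Fano manifold of dimension $n$ over an algebraically closed field $k$. For a closed subset $Z\subseteq X$, let $\N(Z,X)\subseteq\N(X)$ be the span of the numerical classes of the curves in $Z$. For a prime divisor $D$ we set $c(D):=\codim\N(D,X)$. The \emph{Lefschetz defect} of $X$ is
$$c_X:=\max\{c(D)\mid D\subset X\text{ a prime divisor}\}.$$

For $k=\mathbb{C}$, Casagrande \cite[Theorems 1.1 and 3.3]{C12} proved that $c_X\leq 8$. She also proved that $X$ splits off a del Pezzo surface if $c_X\geq 4$, and that $X$ has a flat del Pezzo fibration over a Fano manifold if $c_X=3$. Later work describes the cases $c_X=3$ \cite{CRS} and $c_X=2$ \cite{C26}, and extends the bound to mildly singular varieties \cite{DN}.

These results all depend on a Mori program for $-D$, which exists in characteristic zero by \cite{BCHM}. In positive characteristic and arbitrary dimension, no such program is available. Moreover Fano manifolds can violate Kodaira vanishing \cite{To}, and can even have $H^1(X,\ol_X)\neq 0$ \cite{WW}. As far as we know, the only bound on $c_X$ in this setting comes from the classification in dimension at most three (see \cite{T26} and its references). We prove Casagrande's bound in every positive characteristic and every dimension, together with a structure theorem.

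\begin{thm}\label{main}
Let $X$ be a Fano manifold of dimension $n$ over an algebraically closed field of characteristic $p>0$. Every prime divisor $D\subset X$ satisfies
$$\rho_X-\rho_D\leq\codim\N(D,X)\leq 8.$$
If $c_X\geq 3$, there is an equidimensional contraction $\pi\colon X\to T$ with $\dim T=n-2$ and $\rho_X-\rho_T=c_X+1$, which has the following properties.
\begin{enumerate}[$(i)$]
\item If $p\geq 3$, then $T$ is a Fano manifold and $\pi$ is flat.
\item If $p\geq 5$ and $c_X\geq 4$, then $X\times_TT'\cong S\times T'$ over $T'$, for a finite \'etale cover $T'\to T$ and a smooth del Pezzo surface $S$. If moreover $X$ is simply connected, then $X\cong S\times T$ and $\rho_S=c_X+1$.
\end{enumerate}
\end{thm}

The bound $8$ is attained by $S\times\pr^{n-2}$, where $S$ has degree one.

The structure statement is weaker than the complex one in two respects. First, we do not prove $(i)$ for $p=2$, nor $(ii)$ for $p\leq 3$. Second, $(ii)$ involves a cover. The fundamental group of a Fano manifold is finite of order prime to $p$ \cite{CL}, and we do not address whether it is always trivial. Removing the cover requires information of this kind. Indeed $G=\mathbb{Z}/3$ acts on the Fermat cubic surface $S$ with weights $(0,0,1,1)$, and $\rho_{S/G}=5$. A free action of $G$ on a Fano manifold $T'$ would make $(S\times T')/G$ a Fano manifold of defect at least $4$, fibered over $T'/G$ with non-trivial monodromy.

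The main step towards Theorem \ref{main} is the following analogue of \cite[Proposition 2.5]{C12}.

\begin{thm}\label{lines}
Let $X$ be a Fano manifold in characteristic $p>0$, and $D\subset X$ a prime divisor with $c(D)\geq 2$. There are pairwise disjoint prime divisors $E_1,\dotsc,E_{c(D)-1}$ such that $E_i$ is covered by rational curves $f_i$ with
$$-K_X\cdot f_i=1,\qquad E_i\cdot f_i=-1,\qquad D\cdot f_i>0.$$
In particular, $c_X\leq 1$ if $X$ has pseudo-index greater than one.
\end{thm}

We record some consequences for the Picard number. Over $\mathbb{C}$, the last one is due to Tsukioka \cite[Proposition 5]{Ts}, and the others are in \cite{C12}.

\begin{corollary}\label{cor}
Let $X$ be a Fano manifold of dimension $n$ in characteristic $p>0$.
\begin{enumerate}[$(1)$]
\item If $X$ maps onto a projective surface $Y$, then $\rho_Y\leq 9$.
\item If $n=4$ and $c_X\geq 3$, then $\rho_X\leq 18$.
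\item If $n\geq 3$ and $X$ contains a prime divisor of Picard number one, then $\rho_X\leq 3$.
\end{enumerate}
\end{corollary}

\medskip
\noindent\textbf{Outline of the paper.}
Section \ref{frob} provides a substitute for the Mori program. We take a class $L$ that is numerically trivial on $D$ and a general big class $H$. We then consider the first $t$ for which $L$ is non-trivial on a component $Z$ of the augmented base locus of $H-tD$. Intersection theory shows that the moving part of $H-tD$ has numerical dimension at least $\dim Z-1$ on $Z$. Using the trace of Frobenius, we deduce that $Z$ is fibered in curves, and that these curves have anticanonical degree one when $Z\neq X$. The lifting of sections is a form of Schwede's $F$-adjunction \cite{Sc}. The cutting procedure in Lemma \ref{socle} and \ref{cut} is adapted from Cascini, Tanaka and Xu \cite[\S3]{CTX}, and the volume estimate in \ref{fibr} is as in \cite{BFJ}. The degree count in \ref{degree} is in the spirit of Shokurov's saturation argument on curves.

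Section \ref{maximal} treats the case $c_X\geq 3$. The linear algebra of disjoint divisors, and the plan of composing a conic bundle with a second ruling, come from \cite[\S3]{C12}. Having no contraction theorem, we construct each morphism directly from families of rational curves. When no conic bundle appears, we use a numerical two-ray game, modelled on Sarkisov links between del Pezzo surfaces over non-closed fields. Section \ref{appl} collects the proofs of the statements above.

\medskip
\noindent\textbf{Notation and terminology.}
From now on $X$ is a Fano manifold over $k$, the characteristic is $p>0$, and $\Theta:=-K_X$. The results are classical for $n\leq 2$, so we assume $n\geq 3$. By spreading out and specializing, they are unaffected by enlarging the algebraically closed field $k$, so we also assume that $k$ is uncountable.

A \emph{contraction} is a morphism $\pi$ onto a normal projective variety with $\pi_*\ol=\ol$. A \emph{line} is a rational curve of anticanonical degree one. A \emph{$\pr^1$-fibration} is a smooth projective morphism with fibers $\pr^1$. We often omit pull-backs, and identify curves and divisors with their numerical classes.

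We write $\K(Z)\subseteq\NN(X)$ for the space of classes that are numerically trivial on $Z$. Thus $c(D)=\dim\K(D)$. A prime divisor $D'\neq D$ lies in $\K(D)$ if and only if it is disjoint from $D$.

We use the following facts, which hold in every characteristic.
\begin{enumerate}[$\bullet$]
\item The cone of curves of $X$ is spanned by finitely many rational curves \cite[III.1]{Ko}.
\item \emph{Bend and break.} If $N$ is a nef $\Q$-divisor on $X$ that is not big, then $X$ is covered by rational curves $C$ with $N\cdot C=0$. This is \cite[II.5.8]{Ko}, applied to complete intersection curves of $N+\eps\Theta$ with $\eps\to 0$.
\item \emph{Hodge index theorem} \cite{Kl}. Let $H$ be ample on a projective variety $Z$ of dimension $d\geq 2$. If $L\cdot H^{d-1}=0$, then $L^2\cdot H^{d-2}\leq 0$, with equality only if $L\equiv 0$.
\end{enumerate}

\section{Frobenius and prime divisors}\label{frob}
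\subsection{Base loci and the trace map}
The augmented base locus $\Bp(B)$ of $B\in\NN(X)$ is the intersection of the supports of the effective $\R$-divisors $G$ such that $B-G$ is ample. It equals the stable base locus of $B-a$, for every sufficiently small ample $a$ with $B-a$ rational. Moreover $\Bp(B')\subseteq\Bp(B)$ for $B'$ close to $B$. See \cite[\S1]{ELMNP}, where the arguments do not involve the characteristic.

For a subvariety $Z\subseteq X$, consider the open convex cone
$$\E_Z:=\{B\in\NN(X)\mid Z\not\subseteq\Bp(B)\}.$$
It contains the ample cone. Its closure contains every line bundle having a section that is non-zero on $Z$. If $z\in Z$ is very general, then $\E_W=\E_Z$ for every subvariety $W$ with $z\in W\subseteq Z$.

\begin{remark}\label{sections}
Let $S_q$ be line bundles, indexed by an infinite set of positive integers, with $S_q/q\to S\in\E_Z$. Then for $q\gg0$ the bundle $S_q$ has a section that is non-zero on $Z$. Indeed, choose an effective $\Q$-divisor $G$ not containing $Z$ with $S-G$ ample. Then $S_q-\lfloor qG\rfloor$ is globally generated for $q\gg 0$, by Fujita vanishing and Castelnuovo--Mumford regularity.
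\end{remark}

In this section $q=p^e$ denotes a power of $p$. The trace $\Tr\colon\Fr^e_*\omega_X\to\omega_X$ of the absolute Frobenius gives, for every line bundle $B$, a map
$$\Tr\colon H^0\bigl(X,K_X+q(B-K_X)\bigr)\longrightarrow H^0(X,B).$$
Let $(\ol,\m)$ be the local ring of a smooth variety at a scheme point, and $J\subset\ol$ an ideal. By Fedder's lemma \cite[Lemma 1.6]{Fe},
\begin{equation}\label{fedder}
\Tr(g\ol)\subseteq J\quad\Longleftrightarrow\quad g\in J^{[q]}.
\end{equation}
We call $g$ a \emph{$q$-socle} for $J$ if $g\notin J^{[q]}$ and $g\m\subseteq J^{[q]}$.

\begin{lemma}\label{socle}
Let $Z\subseteq X$ be a subvariety, and $(\ol,\m)$ its local ring at a scheme point of its smooth locus. Let $J\subseteq\m$ be an ideal of colength at most $2$. Suppose that $t_j\in H^0(X,B_j)$, for $j=1,\dotsc,r$, form a system of parameters of $\ol$, with
$$t_j\in\m^{\mu_j}+(t_1,\dotsc,t_{j-1}).$$
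Then for every $q$ there is a $q$-socle for $J$ of the form $h\,t_1^{a_1}\cdots t_r^{a_r}$. Here $h$ is a section on $X$ of a line bundle independent of $q$, and
$$a_j\leq 2rq/\mu_j,\qquad a_1\geq q/\operatorname{ord}_{\m}(t_1)-1.$$
\end{lemma}
\begin{proof}
Choose $a_1,a_2,\dotsc$ in turn, each as large as possible subject to $t_1^{a_1}\cdots t_j^{a_j}\notin J^{[q]}$. Modulo $J^{[q]}$, this partial product is killed by $t_1,\dotsc,t_j$. The inequalities follow from $\m^{2rq}\subseteq J^{[q]}\subseteq\m^q$.

Now fix generators of $\m$, and let $h$ be a monomial in them of maximal degree such that $h\prod t_j^{a_j}\notin J^{[q]}$. This product is a $q$-socle. The degree of $h$ is bounded, because $(t_1,\dotsc,t_r)$ is $\m$-primary. Hence, up to a unit, $h$ is a section of a fixed ample line bundle.
\end{proof}

Suppose that a section $g'$ is a $q$-socle for the maximal ideal of $\ol_{X,Z}$. Near a general point of $Z$, choose coordinates with $Z=\{x_1=\dots=x_r=0\}$. Modulo $(x_1^q,\dotsc,x_r^q)$ we have $g'=w(x_1\cdots x_r)^{q-1}$, with $w$ a unit. Therefore
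\begin{equation}\label{adj}
\Tr(g's)_{|Z}=\Tr_Z\bigl((ws)_{|Z}\bigr)
\end{equation}
near this point, where $\Tr_Z$ is the trace map of $Z$.

\subsection{Moving along the segment $H-tD$}
By a \emph{conic fibration} on $X$ we mean a proper morphism $X^0\to Y^0$, defined on a dense open subset of $X$, whose generic fiber is a curve with $H^0(\ol)=k(Y^0)$. This curve is regular with ample anticanonical bundle, so it is a geometrically irreducible conic. The class $F$ of a general fiber satisfies $\Theta\cdot F=2$.

\begin{proposition}\label{wall}
Let $D\subset X$ be a prime divisor, $H,L\in\NN(X)$, and $t_0>0$. Set $A:=H-t_0D$, and let $Z$ be an irreducible component of $\Bp(A)$, of dimension $d\geq 1$. Assume that:
\begin{enumerate}[$\bullet$]
\item $L$ is numerically trivial on $D$, and on $\Bp(H-tD)$ for $0\leq t<t_0$;
\item $L\cdot H^{d-1}\cdot Z\neq 0$.
\end{enumerate}
Then the following hold.
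\begin{enumerate}[$(1)$]
\item If $Z\neq X$, there is a line $C$ with $A\cdot C=0$ and $L\cdot C\neq 0$.
\item If $Z=X$, there is a conic fibration with $L\cdot F\neq 0$, such that $F^{\perp}$ is the unique supporting hyperplane of the pseudo-effective cone at $A$.
\end{enumerate}
\end{proposition}

The proof occupies \ref{setup}--\ref{degree}.

\begin{parg}\label{setup}{\bf Set-up.}
Put $\E:=\E_Z$. Since $L_{|Z}\not\equiv 0$, the variety $Z$ lies neither in $D$ nor in $\Bp(H-tD)$ for $0\leq t<t_0$. Hence
$$A\in\overline{\E}\smallsetminus\E.$$
Choose rational numbers $s_i\nearrow t_0$ and $\Q$-divisors $H_i\to H$ such that $A_i:=H_i-s_iD$ satisfies $\Bp(A_i)\subseteq\Bp(H-s_iD)$. Let $X_i\to X$ be the blow-up of the base ideal of a sufficiently divisible multiple of $A_i$. On $X_i$ write $A_i=P_i+N_i$, where $P_i$ is the moving part and $N_i$ the fixed part. Then $P_i$ is nef, and $P_i+\eps\Theta$ is ample for every $\eps>0$. Intersections of $P_i$ with subvarieties of $X$ are computed on strict transforms.

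The divisor $H_i-P_i=s_iD+N_i$ lies over a closed set on which $L$ is numerically trivial. Therefore
\begin{equation}\label{key}
L\cdot P_i^{d-1}\cdot Z=L\cdot H_i^{d-1}\cdot Z\longrightarrow L\cdot H^{d-1}\cdot Z\neq 0.
\end{equation}

By Dirichlet's theorem there are line bundles $M\equiv mA+\theta$ with $m$ arbitrarily large and $\theta$ arbitrarily small. We call them \emph{approximations}.
\end{parg}

\begin{parg}\label{cost}{\bf Costs.}
Write $B\preceq B'$ if $B'-B\in\overline{\E}$. A sequence of sections $g_q\in H^0(X,G_q)$ has \emph{cost at most $\beta$} if the classes $G_q/q$ are bounded and all their limit points are $\preceq\beta$.

Suppose that $Z\neq X$. For a suitable small ample $a$, the variety $Z$ is a component of the base locus of a multiple of $A-a$. General sections of this multiple give a system of parameters of $\ol_{X,Z}$. Lemma \ref{socle} then yields $q$-socles $g'_q$ for the maximal ideal, with $\sum a_j/q$ bounded and bounded away from zero for large $q$. Their cost is thus at most $\lambda A-2\eta\Theta$, for some $\lambda,\eta>0$. If $Z=X$, we set $g'_q:=1$ and $\eta:=1/2$.

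Fix an integer $\tau\geq 8d^2/\eta$. Consider a system of parameters $t_j$ of a local ring of $Z$, as in Lemma \ref{socle}. We call it \emph{cheap} if each $t_j$ is a section of some $m(A_i+\eps\Theta)$, where
$$A-A_i+\eps\Theta\ \text{ is ample}\qquad\text{and}\qquad \mu_j\geq m\eps\tau/2.$$
Here $m,i,\eps$ may depend on $j$. In this case $a_jB_j/q\preceq\frac{4d}{\eps\tau}(A+2\eps\Theta)$. Let $g''_q$ be the socles given by the lemma. After increasing $\lambda$, the products $g_q:=g'_qg''_q\in H^0(X,G_q)$ have cost at most
\begin{equation}\label{beta}
\beta:=\begin{cases}\lambda A-\eta\Theta&\text{if }Z\neq X,\\ \lambda A+\Theta/2&\text{if }Z=X.\end{cases}
\end{equation}
The class $\beta$ does not depend on the ideal $J$.
\end{parg}

\begin{parg}\label{cut}{\bf Through a very general point $z\in Z$ there is a curve $C\subseteq Z$ with $\liminf P_i\cdot C=0$.}
We take $z$ smooth on $Z$, outside every $\Bp(A_i)$, with $\E_z=\E$, and such that \eqref{adj} holds at $z$ for every $g'_q$. Suppose that there is no such curve. Cutting by very general hypersurfaces through $z$, we get
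$$\liminf P_i\cdot\Theta^{\dim W-1}\cdot W>0$$
for every positive-dimensional subvariety $W\subseteq Z$ through $z$.

We construct a cheap system of parameters of $\ol_{Z,z}$. Suppose that $t_1,\dotsc,t_{j-1}$ have been chosen. Let $W_a$ be the components through $z$ of their zero locus in $Z$; they have dimension $r=d-j+1$. For small rational $\eps$ and large $i$, we have
$$(P_i+\eps\Theta)^r\cdot W_a\geq\eps^{r-1}P_i\cdot\Theta^{r-1}\cdot W_a>(\eps\tau)^r\operatorname{mult}_zW_a.$$
We count parameters and use Serre vanishing on $X_i$. This gives sections $v_a$ of some $m(P_i+\eps\Theta)$ whose restriction to $W_a$ is non-zero and lies in $\m_z^{m\eps\tau}$. Let $w_a$ be sections of a fixed multiple of $P_i+\eps\Theta$, with $w_a$ non-zero on $W_a$ and zero on the other components. For $N\gg 0$, the section $\sum w_av_a^N$ has the required order modulo the radical of $(t_1,\dotsc,t_{j-1})$. We take for $t_j$ a high $p$-th power of this section, so that the same holds modulo $(t_1,\dotsc,t_{j-1})$ itself.

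Let $J\subseteq\m_z$ have colength at most $2$, and let $g_q$ be as in \ref{cost}. Let $B$ be a line bundle with $B+\Theta-\beta\in\E$. By Remark \ref{sections}, for some $q$ there is a section $s$ of $K_X+q(B-K_X)-G_q$ with $s(z)\neq0$. By \eqref{adj}, the section $\Tr(g_qs)\in H^0(X,B)$ restricts to $\Tr_Z(g''_qw)\in\ol_{Z,z}$, with $w$ a unit. Since $\ol_{Z,z}=kw+\m_z$, it follows from \eqref{fedder} that this element lies in $(J:\m_z)\smallsetminus J$.

If $Z\neq X$, we take $J=\m_z$ and $B=K_X+M$, with $M$ an approximation. We obtain $B\in\overline{\E}$. Hence $mA=B+(\Theta-\theta)\in\E$, a contradiction.

If $Z=X$, we can take $B=M$ whenever $m>\lambda$ and $\Theta/2+\theta$ is ample. Varying $J$, we see that $|M|$ separates tangent vectors at $z$, so $M$ is big. Choose a second approximation $M'\equiv m'A+\theta'$, with $m'>m+\lambda$ and $\theta'$ very small. Then $M'-M$ is big for the same reason. Hence $m'A=(M-\theta')+(M'-M)$ is big, again a contradiction.
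\end{parg}

\begin{parg}\label{fibr}{\bf These curves form a fibration of $Z$.}
The data chosen in \ref{setup}, and the sections $g'_q$, are defined over a countable algebraically closed field $k_0$. Take $z$ generic over $k_0$, and pass to a subsequence with $P_i\cdot C\to 0$. Spread $C$ out over $k_0$, and cut the parameter space by very general hyperplanes. We get a contraction $U\to V$ of normal projective varieties, of relative dimension one, and a generically finite surjection $U\to Z$. The very general fiber $C_v$ is conjugate to $C$, so $P_i\cdot C_v\to0$. By flattening, we may assume that $U\to Z$ factors through a finite morphism $u\colon U\to Z'$, where $Z'$ is a normal birational model of $Z$.

For a fixed large $m$, all the classes $m\Theta-P_i$ are effective on the strict transforms of $Z$. So the mixed intersection numbers of $P_i$ with fixed classes on $U$ are bounded. After passing to a subsequence, we can define a linear form on $\NN(U)$ by
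$$\alpha(G):=\lim P_i^{d-1}\cdot G.$$
By \eqref{key} we have $\alpha(L)\neq0$. We claim that
\begin{equation}\label{siu}
\text{if }\alpha(G)>0,\text{ then }P_i+\eps G\text{ is big for all small }\eps>0\text{ and all large }i.
\end{equation}
Indeed, write $G=G_1-G_2$ with $G_1$ and $G_2$ ample. Then, uniformly in $i$,
$$(P_i+\eps G_1)^d-d\eps(P_i+\eps G_1)^{d-1}\cdot G_2\geq d\eps P_i^{d-1}\cdot G-O(\eps^2).$$
Positivity of the left side implies bigness, by Siu's criterion \cite[Theorem 2.2.15]{La}, whose proof is characteristic free.

Since $P_i\cdot C_v\to 0$, it follows from \eqref{siu} that $\alpha(G)>0$ implies $G\cdot C_v\geq 0$. Hence \emph{$\alpha$ is a positive multiple of $C_v$}. In particular $L\cdot C_v\neq 0$.

Let $G$ be the pull-back to $U$ of a very ample bundle on $V$, and let $A'$ be its norm to $Z'$. The line bundle $A'$ is globally generated, so it defines a morphism $\varphi$ on $Z'$. It has positive degree on the image of every curve of $U$ that is not contracted in $V$. On the other hand, the projection formula gives $\alpha(u^*A')=\deg(u)\,\alpha(G)=0$. Thus $\varphi$ contracts $u(C_v)$, and for general $v$ this curve is a component of a fiber of $\varphi$.
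\end{parg}

\begin{parg}{\bf The case $Z=X$.}
The exceptional locus of $Z'\to X$ is the support of an effective Cartier divisor $E'$. Suppose that $\alpha(E')>0$. Apply \eqref{siu} to $E'-\delta\Theta$ with $\delta>0$ small, push forward to $X$, and let $i\to\infty$. We find that $A-\eps\delta\Theta$ is pseudo-effective, although $A$ is not big. So the general $u(C_v)$ misses $E'$. The Stein factorization of $\varphi$ therefore gives a conic fibration on $X$, with $L\cdot F\neq 0$.

In the same way, if $G\in\NN(X)$ and $G\cdot F>0$, then $A+\eps G$ is pseudo-effective for small $\eps$. Hence every supporting hyperplane at $A$ equals $F^\perp$. This proves (2).
\end{parg}

\begin{parg}\label{tocurve}{\bf The case $Z\neq X$: adjunction to a curve.}
We have $\alpha(\Theta-\tau A')>0$. By \eqref{siu}, for small rational $\eps$ and large $i$, some multiple $m(P_i+\eps\Theta-\eps\tau A')$ has a non-zero section $s_0$ on a normal birational model of $Z$. Set $\mu:=m\eps\tau$. For $y\in H^0(Z',A')$, the product $s_0y^\mu$ is a section of $m(P_i+\eps\Theta)$ on the normalization of the strict transform of $Z$ in $X_i$.

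Replace $s_0$ by a high power, multiplied by a fixed section of a multiple of $P_i+\eps\Theta$ lying in the conductor, and change $m$ and $\mu$ accordingly. Then all the sections $s_0y^\mu$ descend to the strict transform of $Z$. They extend to $X_i$ by Serre vanishing, and we still have $\mu\geq m\eps\tau/2$.

Now let $C\subseteq Z$ be the image of a very general $C_v$. Choose $y_1,\dotsc,y_{d-1}$ that cut out $\varphi(u(C_v))$ as an isolated point of $\varphi(Z')$. The sections $s_0y_j^\mu$ form a cheap system of parameters of $\ol_{Z,C}$. (If $d=1$, then $C=Z$ and the system is empty.) By \ref{cost}, \eqref{fedder} and \eqref{adj}, we get sections $g_q\in H^0(X,G_q)$ of cost at most $\lambda A-\eta\Theta$, such that $s\mapsto\Tr(g_qs)$ induces a non-zero map
\begin{equation}\label{onC}
\Fr^e_*\ol_C\bigl((q-1)\Theta-G_q\bigr)\longrightarrow\ol_C.
\end{equation}
Moreover $\E_C=\E$, so every class in $\overline{\E}$ has non-negative degree on $C$.
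\end{parg}

\begin{parg}\label{degree}{\bf The case $Z\neq X$: the degree of $C$.}
Let $\widetilde{C}$ be the normalization of $C$, and $g_0$ its genus. We say that a line bundle $B$ on $X$ \emph{carries degree $a$}, where $a\geq 2g_0+1$, if the following holds. There are a line bundle $\M$ of degree $a$ on $\widetilde{C}$, and a non-zero rational map of line bundles $\M\dashrightarrow B_{|\widetilde{C}}$, which sends every global section of $\M$ to the restriction of an element of $H^0(X,B)$.

We note two properties.
\begin{enumerate}[$\bullet$]
\item If $B$ is ample and $N\gg0$, then $NB$ carries degree $NB\cdot C-c_0$, where $c_0$ is the degree of the conductor on $\widetilde{C}$.
\item If $B$ and $B'$ carry degrees via $\M$ and $\M'$, then $B+B'$ does so via $\M\otimes\M'$. Indeed multiplication of sections on $\widetilde{C}$ is surjective in this range of degrees \cite[Theorem 6]{Mu}.
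\end{enumerate}

Let $M\equiv mA+\theta$ be an approximation with $m>\lambda$ and $\eta\Theta+\theta$ ample. We claim that \emph{if $B$ carries degree $a\geq 2g_0+2$, then $B+K_X+M$ carries degree $a-1$.}

Let $B$ carry degree $a$ via $\M$, and fix a line bundle $B_0$ that carries some degree via $\M_0$. By Remark \ref{sections}, for some $q$ the bundle $K_X+qM-G_q-B_0$ has a section $s$ that is non-zero on $C$. Consider
$$H^0(X,qB+B_0)\longrightarrow H^0(X,B+K_X+M),\qquad t\mapsto\Tr(g_qst).$$
Fix a point $x\in\widetilde{C}$. By \eqref{onC}, the map above induces a non-zero rational map
$$\M(-x)\otimes(\Fr^e_*\M_0)(x)=\Fr^e_*(\M^q\otimes\M_0)\dashrightarrow(B+K_X+M)_{|\widetilde{C}},$$
which sends global sections to restrictions of sections on $X$. Since $H^1(\widetilde{C},\M_0)=0$, the vector bundle $(\Fr^e_*\M_0)(x)$ is generated by global sections at $x$, hence generically. A suitable section of it gives the required map from $\M(-x)$, and the claim follows.

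Starting from $NB$ with $B$ ample, we can apply the claim $NB\cdot C-O(1)$ times. Dividing by $N$ and passing to the limit, we get
$$B+(B\cdot C)(K_X+M)\in\overline{\E}.$$
By continuity this holds for every real ample class $B$. Take $B=\Theta+\delta A$ with $\delta>0$ small, and put $b:=B\cdot C$. Then
$$(\delta+bm)A-\bigl((b-1)\Theta-b\theta\bigr)\in\overline{\E}.$$
If $b>1$, choosing $\theta$ small gives $A\in\E$, which is false. So $\Theta\cdot C+\delta A\cdot C\leq 1$. Since $A\cdot C\geq0$, we conclude that
$$\Theta\cdot C=1\qquad\text{and}\qquad A\cdot C=0.$$

Finally, by the bound on the cost, the degree of $(q-1)\Theta-G_q$ on $C$ tends to infinity. If $C$ had positive arithmetic genus, we could compose \eqref{onC} with an inclusion $\ol_C\to\omega_C$. Duality would give $H^1(C,(q-1)\Theta-G_q)\neq 0$ for all $q$, which is absurd. Hence $C\cong\pr^1$, and Proposition \ref{wall} is proved.\qed
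\end{parg}

\subsection{Ruled divisors}
Let $l$ be a line, or a rational curve of minimal anticanonical degree in an extremal ray. Let $V$ be a component of $\operatorname{RatCurves}^n(X)$ containing $l$. By \cite[II.1.2 and II.2]{Ko}, $V$ is normal and projective, of dimension at least $\Theta\cdot l+n-3$. It carries a universal $\pr^1$-fibration $U\to V$, with a map $u\colon U\to X$. We call $E:=u(U)$ the \emph{locus} of $l$, and the members of the family its \emph{fibers}.

\begin{lemma}\label{family}
In this situation, let $\Delta$ be an effective divisor on $X$.
\begin{enumerate}[$(1)$]
\item If $\Delta\cdot l=0$ and $\Delta$ meets $E$, then $\Delta$ contains a fiber.
\item If $\Delta\cdot l>0$, every curve in $E$ other than a fiber is numerically equivalent to $al+bC$, where $b>0$ and $C$ is a curve in $E\cap\Delta$. Hence $\N(E,X)=\R l+\N(E\cap\Delta,X)$.
\item Suppose that $\Delta$ meets $l$ and contains no curve numerically proportional to $l$. Then $u$ is finite. If also $E\neq X$, then $l$ is a line, $E$ is a divisor, and $E\cdot l\geq -1$. The condition $E\neq X$ holds when $\Delta$ is prime with $c(\Delta)\geq 2$.
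\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear. Part (2) holds because the ruled surface over the normalization of a curve in $V$ has Picard number $2$.

Suppose that $u$ contracts a curve. The ruled surface containing it maps onto a surface all of whose curves are proportional to $l$. This surface meets $\Delta$ in at least a curve, against the hypothesis of (3). So $u$ is finite, and $\dim E\geq\Theta\cdot l+n-2$. If $E\neq X$, then $l$ is a line and $\dim V=n-2$. A general fiber meets the smooth locus of the hypersurface $E$, so \cite[II.1.3]{Ko} gives
$$n+1\geq\dim_{[l]}\operatorname{Hom}(\pr^1,E)\geq -K_E\cdot l+n-1=n-E\cdot l.$$
The last assertion follows from (2).
\end{proof}

A \emph{ruled divisor} is a pair $(E,f)$, where $f$ is a line whose locus is a divisor $E$, the map $u$ is finite, and $E\cdot f=-1$. We do not require $E$ to be smooth. Since lines form a bounded family, there are finitely many ruled divisors.

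\begin{proposition}\label{step}
Let $D$ be a prime divisor. Let $(E_j,f_j)$, for $j=1,\dotsc,s$ with $s\geq 0$, be pairwise disjoint ruled divisors such that $f_j\notin\N(D,X)$. Set $\Sigma:=D\cup E_1\cup\dots\cup E_s$, and assume that $\K(\Sigma)\neq 0$. Then one of the following holds:
\begin{enumerate}[$(a)$]
\item there is a ruled divisor $(E,f)$, disjoint from all $E_j$, with $D\cdot f>0$ and $f\notin\N(\Sigma,X)$;
\item $\dim\K(\Sigma)=1$, and there is a conic fibration with $F\notin\N(\Sigma,X)$ and $E_j\cdot F=0$ for all $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $H$ be the sum of $\sum E_j$ and a small ample class. We choose it so that its coordinates in a rational basis are algebraically independent over $\Q$. We have $\Bp(H)\subseteq\Sigma$ and $H\cdot f_j<0$. Let $t^*$ be the largest $t$ such that $H-tD$ is pseudo-effective.

Take a non-zero rational class $L\in\K(\Sigma)$. Consider the set of $t\in[0,t^*]$ such that $L$ is not numerically trivial on $\Bp(H-tD)$. It is closed, contains $t^*$, and does not contain $0$. Let $t_0$ be its minimum, and let $Z$ be a component of $\Bp(H-t_0D)$ with $L_{|Z}\not\equiv0$. The polynomial $B\mapsto L\cdot B^{\dim Z-1}\cdot Z$ has rational coefficients, and is non-zero by the Hodge index theorem. So it does not vanish at $H$, and Proposition \ref{wall} applies.

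Suppose that $t_0<t^*$. We get a line $f$ with $L\cdot f\neq0$ and $(H-t_0D)\cdot f=0$. Since $f\not\subseteq\Sigma$, we have $H\cdot f>0$, and so $D\cdot f>0$. Take an effective $\R$-divisor $G\equiv H-tD$ with $t_0<t<t^*$. It is negative on $f$ and on every $f_j$. By Lemma \ref{family}(3), the locus $E$ of $f$ is a component of $G$, and $(E,f)$ is a ruled divisor.

Let $a$ and $a_j$ be the coefficients of $E$ and $E_j$ in $G$. Then $a>a_j\,E_j\cdot f$ and $a_j>a\,E\cdot f_j$. Hence one of the non-negative integers $E_j\cdot f$ and $E\cdot f_j$ is zero. If $E$ met $E_j$, one of them would contain a fiber of the other. But $f\notin\N(E_j,X)$. Also $f_j\notin\N(E,X)$: otherwise $f_j\in\R f+\N(D,X)$, and intersecting with $L$ gives $f_j\in\N(D,X)$. So $E\cap E_j=\emptyset$, and $(a)$ holds.

Suppose that $t_0=t^*$. We get a conic fibration with $L\cdot F\neq 0$ and $(H-t^*D)\cdot F=0$. For $0\leq t<t^*$, every effective divisor of class $H-tD$ contains $E_j$ with coefficient at least $-H\cdot f_j>0$. Hence $H-t^*D+(H\cdot f_j)E_j$ is pseudo-effective, which forces $E_j\cdot F=0$. If $\dim\K(\Sigma)=1$, we have $(b)$. Otherwise we repeat the argument, with the same $H$ and with a class $L$ such that $L\cdot F=0$. By the uniqueness in Proposition \ref{wall}(2), this time $t_0<t^*$.
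\end{proof}

\section{Divisors of maximal defect}\label{maximal}
Throughout this section we set $c:=c_X$ and assume that $c\geq 3$. After some preliminaries, we define a \emph{conic configuration} on $X$. We prove Theorem \ref{main} in section \ref{conic} when such a configuration exists, and in section \ref{noconic} when it does not.

\subsection{Preliminary results}
\begin{remark}\label{multi}
Let $U\to V$ be a $\pr^1$-fibration with fiber $f$. Let $\Delta_1,\Delta_2$ be disjoint effective Cartier divisors on $U$, with $e_i:=\Delta_i\cdot f>0$. On the ruled surface over any curve of $V$, the classes $K_{U/V}$ and $f$ form a basis of $\NN$, and both have square zero. We deduce the following (compare \cite[Lemma 2.5]{CRS}).
\begin{enumerate}[$(1)$]
\item A curve of degree zero on $\Delta_1$ is numerically proportional to a curve in $\Delta_2$.
\item $-K_{U/V}\equiv\Delta_1/e_1+\Delta_2/e_2$.
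\item If there is a third such divisor, disjoint from both, then all three are proportional to $-K_{U/V}$. In particular each is numerically trivial on its own support.
\item A class of non-zero degree on $f$, whose square vanishes on all these ruled surfaces, is proportional to $K_{U/V}$.
\end{enumerate}
\end{remark}

\begin{remark}\label{trees}
Consider a covering family of rational curves on $X$. After an alteration of the parameter space, it extends to a family $\mathcal{U}\to\mathcal{V}$ of genus zero stable maps over a projective base. We call its members the \emph{limits} of the family. If the curves meet a divisor $\Delta$, a further base change gives a section $\mathcal{V}\to\mathcal{U}$ that maps into $\Delta$. Let $N$ be a divisor of degree zero on all components of all limits. Then on $\mathcal{U}$ it is the pull-back of its restriction to this section.
\end{remark}

\begin{lemma}\label{ray}
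Let $R$ be an extremal ray of $X$, and $\Delta$ a prime divisor with $c(\Delta)\geq 2$ and $\Delta\cdot R>0$. If $\Delta$ contains no curve with class in $R$, then $R$ is spanned by the fiber of a ruled divisor.
\end{lemma}
\begin{proof}
Let $N$ be a nef $\Q$-divisor that vanishes exactly on $R$. If $N$ is not big, bend and break gives a covering family of rational curves in $R$. Then Remark \ref{trees} gives $\N(X)=\N(\Delta,X)+\R R$, against $c(\Delta)\geq 2$. So $N$ is big, and some effective divisor is negative on $R$. We conclude by Lemma \ref{family}(3).
\end{proof}

The next lemma takes the place of the contraction theorem.

\begin{lemma}\label{semiample}
Let $Y$ be a normal projective variety and $N$ a $\Q$-Cartier divisor on $Y$. Suppose that there are morphisms of projective varieties $u\colon U\to Y$ and $w\colon U\to V$, with $u$ surjective, such that $u^*N\equiv w^*A$ with $A$ ample. Then $N$ is numerically the pull-back of an ample class by a contraction $Y\to Y'$.

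Let $\Psi\subseteq\N(Y)$ be a subspace spanned by curves. If the hypothesis holds for all rational $N$ in a non-empty open subset of $\Psi^\perp$, then these classes give the same contraction, and $\NN(Y')=\Psi^\perp$.
\end{lemma}
\begin{proof}
Replace $U$ by its image in $Y\times V$. Then $u$ is finite, because a curve contracted by $u$ has degree zero on $w^*A$. The norm of $w^*A$ is semiample and numerically equivalent to $\deg(u)N$. This gives the contraction.

In the second situation, all classes in the open set are nef. So a curve on which one of them vanishes has class in $\Psi$. The contracted curves are therefore exactly those with class in $\Psi$, and the assertion follows.
\end{proof}

\begin{remark}\label{disc}
We recall some standard facts on conic bundles; see \cite{T24} for discriminants in arbitrary characteristic. Let $\psi$ be a contraction of a manifold, with one-dimensional fibers and with $-K$ relatively ample. By the theory of regular surfaces, it is a conic bundle over the points of codimension at most one.

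A generically smooth conic bundle $\psi\colon S\to\Gamma$ between regular varieties has a discriminant divisor $\Delta_\psi$, supported on the points with singular fiber. If $\Gamma$ is a projective curve, then $\deg\Delta_\psi=-K_{S/\Gamma}^2$. If $S$ and $\Gamma$ are manifolds and $p\neq 2$, then $\Delta_\psi$ is reduced, and it is smooth exactly where the fiber is a pair of distinct lines.
\end{remark}

The following lemma is due to Ando \cite{An} in characteristic zero.

\begin{lemma}\label{ando}
Assume that $p\neq 2$. Let $\psi\colon X'\to Y$ be a contraction of a projective manifold, with all fibers of dimension one and with $-K_{X'}$ relatively ample. Then $Y$ is smooth and $\psi$ is a flat conic bundle.
\end{lemma}
\begin{proof}
Let $\RR$ be the completed local ring at a closed point of $Y$. Let $\mathcal{X}$ be the base change of $X'$ to $\RR$, and $C_i$ the components of the reduced closed fiber. A general very ample divisor splits over $\RR$ into local components. So there are regular divisors $G_i\subset\mathcal{X}$, finite over $\RR$, with $G_i\cdot C_j=\delta_{ij}$. Taking degrees on the generic fiber gives
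$$\sum_i(-K_{X'}\cdot C_i)\deg(G_i/\RR)=2.$$
If some $G_i$ has degree one, then it is isomorphic to $\operatorname{Spec}\RR$ by normality, and $\RR$ is regular. In this case $\psi$ is flat, all $G_i$ have degree one, and the fiber is a reduced conic.

Otherwise there is a single component $C$, with $-K_{X'}\cdot C=1$, and $G$ has degree $2$. Since $G$ is factorial, taking norms shows that $\operatorname{Cl}(\RR)$ is killed by $2$. The morphism $\psi$ is equidimensional, and is a conic bundle in codimension one. So pull-back identifies $\operatorname{Cl}(\RR)$ with the group of line bundles on $\mathcal{X}$ of degree zero on $C$.

By Grothendieck's existence theorem, this group is the inverse limit of the groups $\operatorname{Pic}^0(C')$, where $C'$ runs over the thickenings of $C$. The transition maps are surjective, because $\dim C=1$. Each $\operatorname{Pic}^0(C')$ is a smooth connected group of dimension $h^1(\ol_{C'})$. It is killed by $2$ and $p\neq 2$, so it is trivial. Hence $H^1(\mathcal{X},\ol)=0$ and $\operatorname{Cl}(\RR)=0$.

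In particular $\ol(-G)\cong\omega_{\mathcal{X}}$, and we have an exact sequence
$$0\longrightarrow\RR\longrightarrow H^0(G,\ol_G)\longrightarrow H^1(\mathcal{X},\omega_{\mathcal{X}})\longrightarrow0.$$
By duality the last term is $\omega_{\RR}$, which is free because $\operatorname{Cl}(\RR)=0$. Thus $G$ is flat over $\RR$, so $\RR$ is regular and $\psi$ is flat. The fiber is a Cohen--Macaulay double structure on $\pr^1$ of arithmetic genus zero, that is, a plane double line.
\end{proof}

Let $D$ be a prime divisor with $c(D)=c$. A \emph{$D$-system} of length $s$ is a collection of pairwise disjoint ruled divisors $(E_i,f_i)$, for $i=1,\dotsc,s$, such that $D\cdot f_i>0$ and the $f_i$ are linearly independent modulo $\N(D,X)$. By Lemma \ref{family}(2),
\begin{equation}\label{dimK}
\dim\K(D\cup E_1\cup\dots\cup E_s)=c(D)-s.
\end{equation}
The next argument is taken from \cite[\S3.1]{C12}.

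\begin{lemma}\label{system}
For a $D$-system of length $s\geq2$, we have $c(E_i)=c$ and
$$\N(D\cap E_i,X)=\N(D,X)\cap E_j^\perp\quad\text{for }i\neq j.$$
If $s\geq 3$, these subspaces all equal a single subspace $W$ of codimension $c+1$. In that case $E_i\in W^\perp$ and $\N(E_i,X)=W\oplus\R f_i$.
\end{lemma}
\begin{proof}
We have $\N(D\cap E_i,X)\subseteq\N(D,X)\cap E_j^\perp$, and the right side has codimension $c+1$. On the other hand $\N(E_i,X)=\R f_i+\N(D\cap E_i,X)$ has codimension at most $c$. This proves the first statement, and the second follows by varying $i$ and $j$.
\end{proof}

\subsection{The case of a conic configuration}\label{conic}
A \emph{conic configuration} consists of a conic fibration with reduced general fiber $F$, together with ruled divisors $(E_i,f_i)$ and $(\wh{E}_i,\wh{f}_i)$, for $i=1,\dotsc,c-1$. We require that the divisors $Z_i:=E_i+\wh{E}_i$ be pairwise disjoint, and that
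\begin{gather*}
F\equiv f_i+\wh{f}_i,\qquad E_i\cdot\wh{f}_i=\wh{E}_i\cdot f_i=1,\qquad c(E_i)=c(\wh{E}_i)=c,\\
\wh{f}_i\notin\N(E_i,X),\qquad f_i\notin\N(\wh{E}_i,X).
\end{gather*}

\begin{lemma}\label{config}
Let $E_1,\dotsc,E_{c-1}$ be pairwise disjoint ruled divisors with $c(E_i)=c$. Suppose that there is a conic fibration with $E_i\cdot F=0$ and $F\notin\N(E_i,X)$ for all $i$. Assume also the following, for every $i$:
\begin{enumerate}
\item[$(*)$] if $(\wh{E},\wh{f})$ is a ruled divisor disjoint from the $E_j$ with $j\neq i$, such that $E_i\cdot\wh{f}>0$ and $\wh{f}\notin\N(E_i,X)$, then $\N(E_i,X)\not\subseteq\N(\wh{E},X)$.
\end{enumerate}
Then $X$ has a conic configuration. Moreover $(*)$ holds if the $E_i$ form a $D$-system.
\end{lemma}
\begin{proof}
The general fiber misses $E_i$, so $E_i$ is covered by components $l$ of limits of the fibers. Such a limit is not contained in $E_i$, and has degree zero on $E_i$. Hence it is a sum $l+\wh{l}$ of two distinct lines, with $E_i\cdot\wh{l}>0$ and $\wh{l}\notin\N(E_i,X)$. In particular the general fiber is reduced. We take $l$ general, so that it lies in no divisor other than $E_i$ that is the locus of a line.

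By Lemma \ref{family}(3), the locus $\wh{E}_i$ of $\wh{l}$ is a divisor. For $j\neq i$ we have $E_j\cdot\wh{l}=0$, and every fiber of $\wh{E}_i$ meets $E_i$. Hence $\wh{E}_i\cap E_j=\emptyset$.

Let $A'$ be the movable divisor on $X$ induced by a very ample divisor on a projective model of the base of the fibration. It is non-negative on $l$ and $\wh{l}$, and zero on $F$. So $A'\cdot\wh{l}=0$, and the fibration contracts the general fiber of $\wh{E}_i$. This curve meets $E_i$, so it is not a general conic. Therefore $\wh{E}_i$ does not dominate the base, and $\wh{E}_i\cdot F=0$. Since $\wh{E}_i\cdot l>0$, we get $\wh{E}_i\cdot\wh{l}=-1$ and $\wh{E}_i\cdot l=1$.

By Lemma \ref{family}(2),
$$\N(E_i,X)=\R l+\N(E_i\cap\wh{E}_i,X),\qquad\N(\wh{E}_i,X)=\R\wh{l}\oplus\N(E_i\cap\wh{E}_i,X).$$
Now $(*)$ gives $l\notin\N(\wh{E}_i,X)$. It follows that $c(\wh{E}_i)=c$, and that $(E_i,l)$ is a ruled divisor by Lemma \ref{family}(3). We take $l$ and $\wh{l}$ as the fibers $f_i$ and $\wh{f}_i$. For $j\neq i$ we have $\wh{E}_j\cdot\wh{f}_i=\wh{E}_j\cdot(F-f_i)=0$, and $\wh{E}_j$ contains no curve meeting $E_i$. So $\wh{E}_i\cap\wh{E}_j=\emptyset$, and we have a conic configuration.

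Suppose now that the $E_i$ form a $D$-system, and let $(\wh{E},\wh{f})$ be as in $(*)$. If $D\cap\wh{E}=\emptyset$, then $D\in\K(\wh{E})\smallsetminus\K(E_i)$ and we are done. Otherwise, for $j\neq i$, Lemma \ref{system} gives
$$\N(D\cap\wh{E},X)\subseteq\N(D,X)\cap E_j^\perp=\N(D\cap E_i,X).$$
This space does not contain $\wh{f}$. So $D\cdot\wh{f}>0$ and $c(\wh{E})=c$. As $\wh{f}\notin\N(E_i,X)$, the spaces $\N(E_i,X)$ and $\N(\wh{E},X)$ are distinct and of the same dimension.
\end{proof}

\begin{proposition}\label{first}
If $X$ has a conic configuration, then Theorem \ref{main} holds for $X$.
\end{proposition}

The proof occupies \ref{horizontal}--\ref{five}.

\begin{parg}\label{horizontal}{\bf Two horizontal divisors.}
The space $\Phi:=\Span(F,f_1,\dotsc,f_{c-1})$ has dimension $c$, and $Z_i\in\Phi^\perp$. The space $\K(Z_1)=\K(E_1)\cap\wh{f}_1^{\perp}$ has dimension $c-1$. Hence it has basis $Z_2,E_2,\dotsc,E_{c-1}$, and
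\begin{equation}\label{KZ}
\K(Z_1)\cap\Phi^\perp=\R Z_2.
\end{equation}
The same holds after permuting the indices. In particular all the $Z_i$ are proportional if $c\geq 4$.

A prime divisor disjoint from $Z_1$ lies in $\K(Z_1)$, so it has degree zero on $F$. If it is not one of the $E_j$ or $\wh{E}_j$, it is non-negative on all $f_j$ and $\wh{f}_j$, and so lies in $\Phi^\perp$. Thus:
\begin{equation}\label{prop}
\text{a prime divisor disjoint from $Z_1$, other than the $E_j,\wh{E}_j$, is proportional to $Z_2$.}
\end{equation}

Apply Proposition \ref{step} to $D=E_1$ and the ruled divisor $\wh{E}_1$. Since $c-1\geq 2$, we get a ruled divisor $(G,g)$ disjoint from $\wh{E}_1$, with $E_1\cdot g>0$ and $g\notin\N(Z_1,X)$. By the description of $\K(Z_1)$, we have $Z_j\cdot g>0$ for all $j$. The divisor $G$ contains no fiber of $E_1$, because these meet $\wh{E}_1$. So $G\cdot F=G\cdot f_1>0$.

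We have $\N(G,X)=\R g+\N(G\cap E_1,X)$, and the last space lies in $\N(E_1,X)\cap\wh{E}_1^\perp$. Hence $c(G)=c$. The space $\N(G,X)+\Phi$ contains $\N(Z_1,X)$ and $g$, so by \eqref{KZ} it is all of $\N(X)$. Therefore
\begin{equation}\label{direct}
\N(X)=\N(G,X)\oplus\Phi.
\end{equation}

Exchanging $E_1$ and $\wh{E}_1$, we get a ruled divisor $\wh{G}$, disjoint from $E_1$, with the analogous properties. Counting dimensions gives
$$\K(E_1)=\K(Z_1)\oplus\R\wh{G},\qquad\K(G)=\bigl(\K(E_1)\cap g^\perp\bigr)\oplus\R\wh{E}_1.$$
In particular
\begin{equation}\label{KG}
\K(G)\subseteq\Span(\wh{G},E_1,\wh{E}_1,\dotsc,E_{c-1},\wh{E}_{c-1}).
\end{equation}
\end{parg}

\begin{parg}\label{classN}{\bf The class $N$.}
Let $H$ be a rational ample class. By \eqref{direct} there is a unique $N\in\Phi^\perp$ with $N-H\in\K(G)$. It is ample on $G$. As $H$ varies, $N$ runs over the rational points of an open subset of $\Phi^\perp$.

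\emph{Let $\gamma$ be a curve contained in $G$, or in some $Z_i$, or in $\wh{G}$ with $Z_1\cdot\gamma=0$. Then $N\cdot\gamma>0$, unless $\gamma$ is a fiber of some $E_i$ or $\wh{E}_i$.}

Indeed $G$ is positive on $f_i$ or on $\wh{f}_i$, say on $f_i$. For curves in $E_i$, apply Lemma \ref{family}(2) with $\Delta=G$. For curves in $\wh{E}_i$, apply it with $\Delta=E_i$, recalling that $f_i\notin\N(\wh{E}_i,X)$. Finally, a curve in $\wh{G}$ with $Z_1\cdot\gamma=0$ is proportional to a curve in $\wh{G}\cap Z_2$, by Remark \ref{multi}(1). This last curve is not a fiber of $E_2$ or $\wh{E}_2$, because $\N(\wh{G},X)\cap\Phi=0$.
\end{parg}

\begin{parg}\label{limits}{\bf Every component of a limit of the conics has class in $\Phi$.}
Suppose first that all the $Z_i$ are proportional, so that $Z_1$ is nef. Let $R\not\subset\Phi$ be an extremal ray with $Z_1\cdot R=0$ and $N\cdot R\leq0$. By \ref{classN}, no curve of $R$ lies in $\wh{G}$ or in any $Z_i$. Since $(N-H)\cdot R<0$, one of the divisors in \eqref{KG} is positive on $R$. By Lemma \ref{ray}, $R$ is spanned by the fiber of a ruled divisor $E$. This divisor is disjoint from $Z_1$, so it is nef by \eqref{prop}, which is absurd.

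So there is no such ray. Hence for $m\gg0$ the class $N+mZ_1$ is nef, and vanishes only on curves with class in $\Phi$. It vanishes on $F$, and the claim follows.

Suppose now that $c=3$ and that $Z_1,Z_2$ are not proportional. Assume that there is a limit $l+l'$ with $l,l'\notin\Phi$. If it meets $Z_i$, then one of its components lies in $Z_i$, because $Z_i\cdot F=0$. Being connected, it misses $Z_1$ or $Z_2$. We number the indices so that it misses $Z_1$, and construct $G,\wh{G},N$ accordingly. We may assume that $N\cdot l\leq 0$. By \ref{classN}, $l$ is not proportional to any curve in $\Sigma:=Z_1\cup Z_2\cup G\cup\wh{G}$.

If $l$ meets $\Sigma$, set $l_0:=l$. Otherwise set $l_0:=l'$. In the latter case $l'\not\subseteq Z_2$, and $l'$ has the same degree as $F$ on each component of $\Sigma$. Hence $l'\notin\N(G,X)$ by \eqref{direct} and \eqref{KG}. Since $G$ and $\wh{G}$ are positive on $l'$, we also have $l'\notin\N(\wh{E}_1,X)$ and $l'\notin\N(E_1,X)$.

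In both cases $l_0\not\subseteq Z_2$, and $l_0$ is not proportional to any curve in $Z_1\cup G$. By Lemma \ref{family}, its locus is a divisor $E$ disjoint from $Z_1$. By \eqref{prop}, $E$ is proportional to $Z_2$. So $E$ meets $G$, we have $G\cdot l_0>0$, and $\N(E,X)\subseteq\N(G,X)+\R l_0$. If $E$ met $Z_2$, it would contain fibers of both $E_2$ and $\wh{E}_2$, contradicting \eqref{direct}. Thus $E$ misses $Z_2$, and so it is proportional to $Z_1$ as well. This is a contradiction.
\end{parg}

\begin{parg}{\bf The contractions.}
By \ref{limits}, we can apply Remark \ref{trees} to $N$ and to the conics, with $\Delta=G$. Lemma \ref{semiample} then gives a contraction $\psi\colon X\to Y$ with $\NN(Y)=\Phi^\perp$. It maps $G$ finitely onto $Y$.

Suppose that $\psi$ contracts a surface. By \ref{classN}, this surface lies in no $Z_i$. A general curve on it has class in $\Phi$, so it misses all the $Z_i$, and is thus proportional to $F$. Then the surface meets $G$ in at least a curve, which is impossible. So all fibers of $\psi$ have dimension one. The general fiber is a smooth conic of class $F$.

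Let $U\to V$ be the family of $(G,g)$. Choose $a$ such that $N':=N-aZ_2$ has degree zero on $g$. On $U$, the class $N'$ is a pull-back from $V$. The corresponding class on $V$ is ample, because $N'\equiv H$ on $G\cap Z_1$. Lemma \ref{semiample}, applied to $U\to Y$, gives a contraction $\zeta\colon Y\to T$ with $\NN(T)=(\Phi+\R g)^\perp$. The induced map $V\to T$ is finite and surjective, so the fibers of $\zeta$ are finite unions of curves $\psi(g)$. Thus
$$\pi:=\zeta\circ\psi\colon X\longrightarrow T$$
is equidimensional, $\dim T=n-2$, and $\rho_X-\rho_T=c+1$.
\end{parg}

\begin{parg}\label{bound}{\bf The bound.}
Let $S\to\Gamma$ be the restriction of $\psi$ over the generic point of $T$. It is a generically smooth conic bundle from a regular surface to a regular curve, and $-K_S$ is ample. Let $\delta$ be the degree of its discriminant. By Remark \ref{disc},
$$0<K_S^2=K_{S/\Gamma}^2-4\deg K_\Gamma=8\bigl(1-h^1(\ol_\Gamma)\bigr)-\delta.$$
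Hence $\deg K_\Gamma=-2$ and $\delta\leq 7$.

The divisors $Y_i:=\psi(Z_i)$ are pairwise disjoint, and they dominate $T$ because $Z_i\cdot g>0$. The fibers of $\psi$ over $Y_i$ are of the form $f_i+\wh{f}_i$. So $c-1\leq\delta$, and therefore $c\leq 8$.
\end{parg}

\begin{parg}{\bf The case $p\geq3$.}
By Lemma \ref{ando}, $Y$ is smooth and $\psi$ is a conic bundle. The divisor $-K_Y$ is $\zeta$-ample, since $\rho_Y-\rho_T=1$ and $\deg K_\Gamma<0$. By the same lemma, $T$ is smooth and $\zeta$ is a conic bundle. In particular $\pi$ is flat.

The scheme $Y\times_TV$ is irreducible, so $U$ maps onto it. Hence all fibers of $\zeta$ are irreducible. By Remark \ref{disc}, $\zeta$ is a $\pr^1$-fibration.

The residue at the nodes trivializes $\omega_{X/Y}$ along $E_i\cap\wh{E}_i$. Hence $-K_Y$ is ample on $Y_i$. Let $e_i$ be the degree of the finite map $Y_i\to T$, and write $Y_1/e_1-Y_2/e_2\equiv\zeta^*B$. By Remark \ref{multi}(2),
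$$-K_Y\equiv\zeta^*(-K_T+B)\ \text{ on }Y_1,\qquad -K_Y\equiv\zeta^*(-K_T-B)\ \text{ on }Y_2.$$
So both $-K_T+B$ and $-K_T-B$ are ample, and $T$ is Fano.
\end{parg}

\begin{parg}{\bf The case $p\geq 5$ and $c\geq 4$.}
By Remark \ref{disc}, $Y_1,Y_2,Y_3$ are connected components of $\Delta_\psi$. So $\Delta_\psi$ is finite over $T$, of degree $\delta\leq 7$. By Remark \ref{multi}(3), all its components are proportional to $K_{Y/T}$, and this class is numerically trivial on $\Delta_\psi$.

Assume first that every component of $\Delta_\psi$ is separable over $T$. Consider the differential $\ol(-\Delta_\psi)\to\Omega_{Y/T}$ on $\Delta_\psi$. It is a map between numerically trivial line bundles, non-zero on each component, so it is an isomorphism. Thus $\Delta_\psi$ is \'etale over $T$. It follows that $\pi$ is a smooth family of del Pezzo surfaces of degree $8-\delta\leq 5$.

Let $T'\to T$ be a connected finite \'etale cover that splits the scheme of $(-1)$-curves in the fibers. Then $X\times_TT'$ is the blow-up of a family of projective planes along at least four sections, fiberwise in general position. Four of these sections identify the family with $\pr^2\times T'$. Any other section maps the projective variety $T'$ to the complement of a line, so it is constant. Hence $X\times_TT'$ is a product over $T'$. If $X$ is simply connected, so is $T$, and $T'=T$.
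\end{parg}

\begin{parg}\label{five}{\bf There is no inseparable component.}
The divisor $\Delta_\psi$ has at least three components and degree at most $7$. So an inseparable component can only occur if $p=5$ and $\Delta_\psi=Y_1+Y_2+Y_3$, with degrees $1,1,5$ after renumbering.

In that case, contract $E_1,E_2,E_3$ over $Y$. We obtain a $\pr^1$-fibration over $Y$, and $X$ is its blow-up along subvarieties $T_i\cong Y_i$. The fibers of the contracted variety over $T$ are Hirzebruch surfaces $\mathbb{F}_e$, with $e\leq 1$ because $X$ is Fano. The parity of $e$ is constant, and it changes if we exchange $E_1$ and $\wh{E}_1$. So we may assume that $e=1$.

Contracting the negative sections, we see that $X$ is the blow-up of a family of planes along $T_3$ and three non-collinear sections $T_0,T_1,T_2$. Since $-K_X$ is ample, $T_3$ misses the sides of the triangle $T_0T_1T_2$. Locally on $T$, take homogeneous coordinates for which $T_0,T_1,T_2$ are the coordinate points. Set $x:=x_1/x_2$ and $y:=x_0/x_2$; these functions are determined up to units of $T$.

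We have $\ol_{T_3}=\ol_T[x]/(x^5-t)$, for a unit $t$. The derivation $\partial:=x\,\partial/\partial x$ and the function $\partial y/y$ are defined on all of $T_3$. So $\partial y/y$ is constant, and on $T_3$ we have $y=wx^a$, where $w$ is a unit of $T$ and $0\leq a\leq 4$. In a fiber, the length five scheme cut out by $T_3$ therefore lies on one of the curves
$$y=w',\qquad y=w'x,\qquad y=w'x^2,\qquad y^2=w'x,\qquad xy=w',$$
with $w'\in k^*$. Each of these is either a line of the plane, or a smooth conic through two coordinate points. Its strict transform in $X$ has anticanonical degree at most $3-5$ or $6-7$, respectively. This is impossible, and Proposition \ref{first} is proved.\qed
\end{parg}

\subsection{The case without conic configurations}\label{noconic}
\begin{proposition}\label{second}
Suppose that $X$ has no conic configuration. Then $c=3$, and there is a flat contraction $X\to T$ onto a Fano manifold of dimension $n-2$, with $\rho_X-\rho_T=4$.
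\end{proposition}

The proof occupies \ref{flatdef}--\ref{base}.

\begin{parg}\label{flatdef}{\bf Adapted and balanced divisors.}
By Proposition \ref{step}, \eqref{dimK} and Lemma \ref{config}, \emph{every $D$-system extends to one of length $c$}, for every $D$ with $c(D)=c$. Fix one system of length $c$. Let $W$ be as in Lemma \ref{system}, and set $\Lambda:=W^\perp$, a space of dimension $c+1$.

A ruled divisor $(E,f)$ is \emph{adapted} if $E\in\Lambda$ and $\N(E,X)=W\oplus\R f$. In this case $\K(E)\subset\Lambda$. Moreover every $x\in\Lambda$ restricts on $E$ to $(x\cdot f)\lambda_E$, where $\lambda_E:=-E_{|E}$.

An adapted divisor $E$ is \emph{balanced} if $\N(E\cap E',X)\subseteq W$ for some prime divisor $E'\in\Lambda$ with $E'\cdot f>0$. Then $\lambda_E$ is nef, and $\lambda_E^2$ vanishes on every surface in $E$. It follows that
\begin{equation}\label{allflat}
\N(E\cap E'',X)\subseteq W\quad\text{for every prime divisor }E''\in\Lambda,\ E''\neq E.
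\end{equation}
Indeed the nef class $\lambda_E$ satisfies $\lambda_E\cdot E''\cdot\Theta^{n-3}=0$, so it is numerically trivial on $E\cap E''$.

Any $c-1$ pairwise disjoint balanced divisors satisfy condition $(*)$ of Lemma \ref{config}. Indeed $\wh{E}\in\K(E_j)\subset\Lambda$ for $j\neq i$. So \eqref{allflat} gives $\N(\wh{E},X)\subseteq W+\R\wh{f}$, and this space does not contain $\N(E_i,X)$.
\end{parg}

\begin{lemma}\label{flat}
Let $(E,f)$ be adapted. Let $(E',f')$ be a ruled divisor with $E\cdot f'>0$, $E'\cdot f>0$ and $f'\notin\N(E,X)$. If $E'\in\Lambda$, or if $E$ is balanced, then both $E$ and $E'$ are balanced.
\end{lemma}
\begin{proof}
Extend $E'$ to an $E$-system of length $c\geq 3$. The other members meet $E$. They contain no fiber of $E$, because all these fibers meet $E'$. So they are positive on $f$. Let $U\to V$ be the family of $E$. By Remark \ref{multi}(3), on $U$ the class $E'$ is proportional to $K_{U/V}$, and $E'$ is numerically trivial on $E\cap E'$.

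If $E$ is balanced, then $\lambda_E$ is also proportional to $K_{U/V}$, by Remark \ref{multi}(4). Hence $E'\in\R E+\K(E)=\Lambda$. So in both cases $E'\in\Lambda$, the class $E'_{|E}$ is a positive multiple of $\lambda_E$, and $\N(E\cap E',X)\subseteq W$. Thus $\N(E',X)\subseteq W+\R f'$, and equality holds because $c(E')\leq c$.
\end{proof}

\begin{parg}\label{link}{\bf Links.}
A \emph{basis} is a set of $c$ pairwise disjoint adapted divisors $(E_i,f_i)$. For a basis, $\K(\bigcup E_i)$ is spanned by one class $L_0$, and $L_0,E_1,\dotsc,E_c$ span $\Lambda$.

Consider either the basis given by the system fixed in \ref{flatdef}, or a basis of balanced divisors. Fix $i$, and apply Proposition \ref{step} to $D=E_i$ and to the $E_j$ with $j\neq i$. Case $(b)$ is excluded by Lemma \ref{config}. So there is a ruled divisor $(E'_i,f'_i)$, disjoint from the $E_j$ with $j\neq i$, such that
$$b':=E_i\cdot f'_i>0\qquad\text{and}\qquad L_0\cdot f'_i\neq0.$$
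The divisor $E'_i$ lies in $\bigcap_{j\neq i}\K(E_j)$, so
$$E'_i\equiv aL_0-bE_i,\qquad\text{where }b=E'_i\cdot f_i.$$
We have $b>0$ because $E'_i$ meets $E_i$, and $a\neq0$ because $E'_i$ is effective. Intersecting with $f'_i$ gives $bb'-1=aL_0\cdot f'_i\neq 0$, so $bb'\geq 2$.

By Lemma \ref{flat}, both $E_i$ and $E'_i$ are balanced. Thus bases of balanced divisors exist, and replacing $E_i$ by $E'_i$ in such a basis gives another one.
\end{parg}

\begin{parg}\label{Q}{\bf The class $Q_H$.}
Let $H$ be an ample class, and set $\langle x,y\rangle:=H^{n-2}\cdot x\cdot y$. For a balanced divisor $(E,f)$, let $d_E:=H^{n-2}\cdot\lambda_E>0$. The class $H_{|E}-(H\cdot f)\lambda_E$ is pulled back from the base of the family of $E$, so its top self-intersection is zero. Hence
$$\langle E,x\rangle=d_E\,(x\cdot f)\quad\text{for }x\in\Lambda,\qquad\langle E,H\rangle=(n-1)\,d_E\,(H\cdot f).$$
In \ref{link} we have $\langle aL_0,aL_0\rangle=\langle E'_i,aL_0\rangle=d_{E'_i}(bb'-1)>0$. By the Hodge index theorem, the form is non-degenerate on $\Lambda$, and negative definite on the orthogonal complement of $\Lambda$.

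Define $Q_H\in\Lambda$ by requiring that $(n-1)Q_H$ be the orthogonal projection of $H$. Then
\begin{equation}\label{QH}
\langle Q_H,Q_H\rangle>0,\qquad\text{and}\qquad Q_H\cdot f=H\cdot f\ \text{ for every balanced }(E,f).
\end{equation}
\end{parg}

\begin{parg}\label{numerics}{\bf We have $c=3$.}
Take $H=\Theta$ and $Q:=Q_\Theta$. For a basis of balanced divisors, set $d_i:=d_{E_i}$ and $d'_i:=d_{E'_i}$. We may take $L_0=Q+\sum E_i$. Then
$$s:=\langle L_0,L_0\rangle=\langle Q,Q\rangle+\sum d_i,$$
so the ratios $r_i:=d_i/s$ satisfy $\sum r_i<1$.

For the link at $i$, we have $L_0\cdot f'_i=1+b'$. Computing $E'_i\cdot f'_i$, $\langle L_0,E'_i\rangle$ and $\langle E_i,E'_i\rangle$ gives
$$a(1+b')=bb'-1,\qquad as=(1+b')d'_i,\qquad bd_i=b'd'_i.$$
Therefore
$$r_i=\frac{b'(bb'-1)}{b(b'+1)^2}.$$
This number is less than $1/4$ if $b'=1$. It equals $2/9$ if $(b,b')=(1,2)$, and it is at least $1/3$ in all other cases. In particular it never equals $1/4$.

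Now choose the basis with $\sum d_i$ maximal. Then each link has $d'_i\leq d_i$, so $b\leq b'$ and $b'\geq2$. Since $c\geq3$ and $\sum r_i<1$, we may assume that the link at $1$ has $(b,b')=(1,2)$. Replacing $E_1$ by $E'_1$ changes $s$ to $8s/9$, so it multiplies the other ratios by $9/8$. None of them can become $1/4$. Hence $r_j\geq1/3$ for $j\geq 2$, and $2/9+(c-1)/3<1$. We conclude that $c=3$.

We keep this basis. For the link at $1$ we have $a=1/3$, that is,
\begin{equation}\label{three}
Q+E_1+E_2+E_3\equiv3(E_1+E'_1).
\end{equation}
\end{parg}

\begin{parg}{\bf The contraction.}
Let $\Psi\subset\N(X)$ be the span of the fibers of all balanced divisors. The classes $f_1,f_2,f_3,f'_1$ form a basis of $\N(X)/W$. Together with \eqref{QH}, this gives $\NN(X)=\Lambda\oplus\Psi^\perp$, so $\dim\Psi=4$.

For a rational ample class $H$, set $N:=H-Q_H$. These classes are the rational points of an open subset of $\Psi^\perp$. Let $U\to V$ be the family of a balanced divisor. On $U$, the class $N$ is a pull-back from $V$. The corresponding class on $V$ is ample, because $N\equiv H$ on a multisection whose curves have class in $W$.

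We show that $N$ is nef. Let $R$ be an extremal ray with $N\cdot R<0$. Then no curve of $R$ lies in a balanced divisor. The six divisors $E_i,E'_i$ span $\Lambda$, and $Q_H\cdot R>0$. So one of them, say $\Delta_0$, is positive on $R$. By Lemma \ref{ray}, $R$ is spanned by the fiber of a ruled divisor $(E,f)$.

Suppose that $E$ is positive on the fiber $f_\Delta$ of one of the six divisors $\Delta$. Then $\Delta\cdot f>0$. Moreover $f\notin\N(\Delta,X)$. Otherwise $f$ would be a negative multiple of $f_\Delta$ modulo $W$, and the divisor linked to $\Delta$ would be negative on $f$. By Lemma \ref{flat}, $E$ is balanced, which is absurd.

So $E$ has degree zero on all six fibers. It meets $\Delta_0$, so it contains a fiber of $\Delta_0$. The numbers $E_i\cdot f'_i$, $E'_i\cdot f_i$ and $E'_j\cdot f'_i$ (for $j\neq i$) are all positive. By repeated use of Lemma \ref{family}(1), $E$ contains a fiber of each of the six divisors. These fibers span the four-dimensional space $\N(X)/W$. But $\N(E,X)\subseteq\R f+\N(\Delta_0,X)$ has dimension at most $2$ modulo $W$. This contradiction shows that $N$ is nef.

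The class $f_1+f'_1$ is non-negative on every prime divisor, and $N$ vanishes on it. So $N$ is not big. By bend and break, there is a covering family of rational curves of degree zero on $N$. All components of its limits have degree zero on $N$, because $N$ is nef. The curves are positive on $Q_H$, so they meet a balanced divisor $\Delta$. After a base change, the section in Remark \ref{trees} lifts to the family $U\to V$ of $\Delta$. Lemma \ref{semiample} now gives a contraction $\pi\colon X\to T$ with $\NN(T)=\Psi^\perp$. Thus $\rho_X-\rho_T=4$.

We have $\pi(\Delta)=T$ and $V\to T$ is finite, so $\dim T=n-2$. On the fibers of $\pi$ we have $\Theta\equiv Q$. The class $Q$ is a combination of balanced divisors, so $Q^3$ vanishes on every threefold. Hence all fibers of $\pi$ have dimension two.
\end{parg}

\begin{parg}\label{base}{\bf The base.}
The generic fiber $S$ of $\pi$ is a regular surface with $-K_S$ ample. The divisors $E_1,E_2,E_3$ restrict to disjoint curves with $K_S\cdot E_i=E_i^2<0$. Contracting them gives a regular del Pezzo surface $S_0$. By \eqref{three} we have $-K_{S_0}\equiv3L$, where $L$ is the image of $E'_1$.

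Let $\overline{S}$ be the normalization of the reduced base change of $S_0$ to the algebraic closure of $k(T)$. By \cite[Theorem 1.1]{T18}, the pull-back of $K_{S_0}$ is $K_{\overline{S}}+C$, where $C$ is effective, and $C=0$ if and only if $S_0$ is geometrically normal. On the minimal resolution of $\overline{S}$, the anticanonical class is $3L$ plus an effective divisor. So this resolution has negative Kodaira dimension and no ruling, and it must be $\pr^2$. Hence $C=0$, the surface $S_0$ is geometrically $\pr^2$, and $L$ has degree one.

Thus the generic fiber of $E'_1\to T$ is a smooth curve of class $f'_1$. Let $U\to V$ be the family of $E'_1$. The finite map $V\to T$ then has a rational section, so it is an isomorphism. \'Etale local sections of $U\to V$ give \'etale local sections of $\pi$ at every point of $T$. A retract of a regular local ring is regular. Hence $T$ is smooth, and $\pi$ is flat.

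The map $E'_1\to T$ is flat too, being equidimensional with Cohen--Macaulay source. Its fibers have anticanonical degree one in $X$ and arithmetic genus zero, so it is a $\pr^1$-fibration. Write $\lambda:=\lambda_{E'_1}$. By Remark \ref{multi}(4) we have $-K_{E'_1/T}\equiv2\lambda$. By adjunction,
$$-K_{E'_1}\equiv(\Theta-Q)_{|E'_1}+2\lambda.$$
Therefore $-K_T$ is the ample class that pulls back to $\Theta-Q$. This proves Proposition \ref{second}.\qed
\end{parg}

\section{Applications}\label{appl}
\begin{proof}[Proof of Theorem \ref{main}]
We have $\dim\N(D,X)\leq\rho_D$, which gives the first inequality. If $c_X\leq 2$, there is nothing else to prove. If $c_X\geq 3$, the statement follows from Propositions \ref{first} and \ref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lines}]
Apply Proposition \ref{step} repeatedly, starting with $s=0$. By Lemma \ref{family}(2), after $s$ steps we have $\dim\K(\Sigma)=c(D)-s$. So case $(a)$ occurs as long as $s\leq c(D)-2$.
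\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), let $D$ be a component of the inverse image of an ample divisor on $Y$. The push-forward $\N(X)\to\N(Y)$ is surjective, and it sends $\N(D,X)$ into a subspace of dimension one. Hence $\rho_Y\leq c_X+1\leq 9$.

For (2), apply this inequality to the surface $T$ of Theorem \ref{main}. We get $\rho_X=\rho_T+c_X+1\leq2c_X+2\leq18$.

For (3), we have $c_X=\rho_X-1$. If $\rho_X\geq 4$, Theorem \ref{main} gives $\rho_T=0$. This is impossible, because $\dim T=n-2\geq 1$.
\end{proof}

\end{document}
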